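# Random walks of graphs with an excluded minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** The boundary theory that circle packings provide for planar graphs is extended to graphs with an excluded minor, and to graphs roughly isometric to them. A transient graph of this kind with bounded degree carries infinitely many linearly independent Dirichlet-finite harmonic functions. If it has one end, then a Dirichlet-finite harmonic map into the unit disc identifies its Poisson boundary with the unit circle. As an application, a one-ended finitely generated group with an excluded asymptotic minor is virtually a surface group.

## 1. Introduction

A triangulation of an open disc of bounded degree is transient exactly when it can be circle packed in the unit disc $\mathbf D$ ([HSc], [Du]). Dubejko [Du] found conductances for which the centers of the circles form a harmonic map of finite energy, and deduced that the simple random walk has non-constant Dirichlet-finite harmonic functions. Benjamini and Schramm obtained such functions on all transient planar graphs of bounded degree ([BeSc1], [BeSc2]; see also [CG], [H]). The circle that bounds a square tiling or a packing was later shown to be the Poisson boundary ([Ge], [ABGN], [HP]).

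All of this work begins with a drawing in the plane. We show that the harmonic map and the circle exist without one, as soon as some countable graph fails to be a minor.

Let $K_\infty$ be the complete graph on countably many vertices. We say that $G$ *coarsely excludes* $H$ if, for some $r$, the graph $H$ is not an $r$-fat minor of $G$ (see Section 2). This holds if $H$ is not a minor of $G$, and also if $G$ is roughly isometric to a graph without an $H$ minor. Graphs $G$ are infinite, connected and locally finite, and $X=(X_n)$ is the simple random walk.

**Theorem 1.1.** *Let $G$ be a transient graph of bounded degree that coarsely excludes $K_\infty$. Then the space of bounded, Dirichlet-finite, harmonic functions on $G$ is infinite-dimensional.*

**Theorem 1.2.** *Suppose in addition that $G$ has one end. Then there is a Dirichlet-finite harmonic map $\Phi:G\to\mathbf D$ with the following properties.*

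1. *Almost surely $\Phi(X_n)$ converges to a point $\Xi\in\partial\mathbf D$. The law of $\Xi$ has no atoms and has full support.*
2. *The bounded harmonic functions on $G$ are exactly the functions $v\mapsto \mathbf E_v\,\varphi(\Xi)$, with $\varphi$ bounded and Borel on $\partial\mathbf D$.*
3. *For $k\ge3$ independent walks, almost surely the ray graph is the cycle given by the circular order of their limits, possibly with one edge removed.*

The ray graph (Definition 3.1) records which pairs of walks can be joined, arbitrarily far out, by paths that keep away from the other walks. Thus (3) says that the circle is determined by $G$.

**Theorem 1.3.** *Let $G$ be a transient graph of bounded degree that coarsely excludes the complete bipartite graph $K_{k+1,n}$. Over each end to which the walk converges with positive probability, the Poisson boundary is a circle as in Theorem 1.2. Over almost every other end it has at most $k$ points.*

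**Theorem 1.4.** *A one-ended vertex-transitive graph that coarsely excludes $K_\infty$ is roughly isometric to the Euclidean or the hyperbolic plane.*

Theorem 1.1 solves a problem of Benjamini, Curien and Georgakopoulos [BCG], who asked for a non-constant bounded harmonic function on transient graphs of bounded degree with an excluded minor. The identification of the Poisson boundary with a circle was known for planar graphs and graphs roughly isometric to them ([Ge], [ABGN], [HP]). In Theorem 1.3 one can take $k=t-2$ if $K_t$ is excluded, and $k=2$ if $G$ is planar.

Theorem 1.4 is a coarse counterpart of a theorem of Thomassen [Th]. It proves the one-ended case of the conjecture of Georgakopoulos and Papasoglu [GP] that a finitely generated group with an excluded asymptotic minor is virtually planar. MacManus [Ma] proved the conjecture for finitely presented groups. Corollary 5.2 gives it for all accessible groups; we do not settle the inaccessible case.

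Our main tool is the random flow line of the electrical current to infinity. A path of small length, measured by the strength of the current, is unlikely to meet an independent flow line. So if Dirichlet-finite functions could not tell the lines apart, we could join them in pairs and build a $K_\infty$ minor. Independent lines and walks are then forced into a circular order, and $\Phi$ is obtained by averaging the indicator functions of sectors between two lines.

Several ideas are borrowed. Metrics of finite area are used to study harmonic functions in [BeSc1], and random paths of small congestion are turned into minors of finite graphs in [BLR]. Ray graphs and the pebble game of Section 3 are due, for ordinary minors, to Bowler et al. [B+]. Level sets of harmonic functions are used as in [Ge] and [HP], and the proof of Theorem 1.3 is modeled on Moore's triod theorem [Mo].

## 2. Preliminaries

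Our reference for networks is [LP]. Let $G=(V,E)$ have graph distance $d$. Fix a vertex $o$, and let $F_n$ be the ball of radius $n$ about it. Fix also an integer $r\ge0$, and put $N(A)=\{v:d(v,A)\le r\}$. Two sets of vertices are *apart* if their distance exceeds $r$.

An *$r$-fat model* of a graph $H$ consists of connected sets $B_i\subset V$, one for each vertex of $H$, and paths $P_{ij}$ from $B_i$ to $B_j$, one for each edge. Any two of these sets must be apart, unless they correspond to an edge and one of its endpoints. If such a model exists, $H$ is an *$r$-fat minor* of $G$ [GP].

A fat minor is a minor, and a minor of an $r$-fat minor is an $r$-fat minor. A rough isometry, or any coarse embedding, carries a sufficiently fat model to an $r$-fat one after a bounded thickening.

A *ray* is an infinite path, not necessarily simple, that visits each vertex finitely often. Two rays belong to the same *end* if they can be joined outside every finite set. A measurable function of a ray is *invariant* if it is unchanged when the ray is replaced by a tail. For a function $f$ and a ray $R=(R_n)$ we write $f(R_\infty)=\lim f(R_n)$.

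We allow the walk $X$ to have edge conductances $c(u,v)>0$, and put $c(v)=\sum_u c(u,v)$. It starts at $o$ unless stated otherwise. In Sections 2–4 we assume that it is transient and that:

**(M)** $K_\infty$ is not an $r$-fat minor of $G$.

**(B)** Either $G$ has bounded degree and the conductances lie between two positive constants, or $r=0$ and $\sup_v c(v)<\infty$.

Theorems 1.1–1.3 will be proved in this generality.

**Remark 2.1.** The walk of [Du] on a locally univalent packing satisfies (B) with $r=0$, whatever the degrees. A triangle of centers with inradius $\varrho$ and angle $\vartheta$ at $v$ contributes $\varrho/(r_u+r_v)$ to the conductance of its side $uv$, where $r_u,r_v$ are the radii. This is at most $\min\{\tan(\vartheta/2),1/2\}\le\vartheta$. Hence $c(v)\le4\pi$.

Write $\mathcal E(f,f')=\sum_{uv\in E}c(u,v)(f(u)-f(v))(f'(u)-f'(v))$. A function is *Dirichlet-finite* if $\mathcal E(f,f)<\infty$. Lipschitz functions of finitely many Dirichlet-finite functions are Dirichlet-finite. By (B),

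$$|f(u)-f(v)|\le\sigma(u)+\sigma(v)\ \text{ on all edges, with }\sigma\in\ell^2(V),\quad\text{implies}\quad\mathcal E(f,f)<\infty.\tag{2.1}$$

Let $D_0$ be the closure of the finitely supported functions in the norm $(f(o)^2+\mathcal E(f,f))^{1/2}$. Each Dirichlet-finite $f$ is uniquely $f_0+h$, with $f_0\in D_0$ and $h$ harmonic, and $h$ is $\mathcal E$-orthogonal to $D_0$.

Let $g(v)$ be the expected number of visits of $X$ to $v$, divided by $c(v)$. Then $g\in D_0$, and $\mathcal E(f_0,g)=f_0(o)$ for all $f_0\in D_0$. The unit current from $o$ to infinity is $\theta(u,v)=c(u,v)(g(u)-g(v))$. The *flow line* $\gamma$ is the Markov chain that starts at $o$ and steps from $u$ to $v$ with probability proportional to $\theta(u,v)^+$. Since $g$ decreases along it, it is a simple ray.

**Theorem 2.2** ([LP, Chapters 3, 9, 14], [ALP]).

1. *The flow line steps from $u$ to $v$ at some time with probability $\theta(u,v)^+$.*
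2. *If $f=f_0+h$ is Dirichlet-finite, then $f(X_n)$ converges almost surely and in $L^2$, and $f(X_\infty)=h(X_\infty)$. In particular, $h(v)=\mathbf E_v f(X_\infty)$.*
3. *The formulas $h(v)=\mathbf E_vZ$ and $Z=h(X_\infty)$ give a bijection between bounded harmonic functions and bounded invariant functions modulo null sets. The invariant null sets do not depend on the starting point.*

The *Poisson boundary* is the measure space of invariant events. We need two consequences of Theorem 2.2.

**Lemma 2.3.** *For a countable family of Dirichlet-finite functions $f_j$, the vectors $(f_j(X_\infty))_j$ and $(f_j(\gamma_\infty))_j$ exist almost surely and have the same law. Moreover, for Dirichlet-finite $f$,*

$$\mathbf E\,|f(X_\infty)-f(o)|\le\sum_{uv\in E}|\theta(u,v)|\,|f(u)-f(v)|.\tag{2.2}$$

*Proof.* The right side of (2.2) is finite by the Cauchy–Schwarz inequality, and it is the expected total variation of $f$ along $\gamma$. So $f(\gamma_\infty)$ exists, and
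$$\mathbf Ef(\gamma_\infty)=f(o)-\mathcal E(f,g)=h(o)=\mathbf Ef(X_\infty).$$
Applying this to bounded Lipschitz functions of finitely many $f_j$ gives the equality of laws. Then (2.2) follows from the same bound for $\gamma$. ∎

**Lemma 2.4.** *To each invariant event $A$ one can assign a set $S(A)\subset V$ which, almost surely on $A$, contains a tail of $X$, in such a way that disjoint events receive sets that are apart.*

*Proof.* By (B) there is $\delta\in(0,1]$ such that $h(v)\ge\delta h(u)$ whenever $h\ge0$ is harmonic and $d(u,v)\le r$. Put $S(A)=\{v:\mathbf P_v(A)>1-\delta/2\}$. The first property follows from Theorem 2.2(3). If $v\in N(S(A))$, then $\mathbf P_v(A)>\delta/2$. Hence $v\notin S(A')$ for any $A'$ disjoint from $A$. ∎

## 3. Rays of graphs with an excluded minor

This section is deterministic. We say that a path can be chosen *far out* if it can be chosen outside any prescribed finite set.

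**Definition 3.1.** Rays $R,R'$ are *separated* if $N(R)\cap N(R')$ is finite. Let $\mathcal I$ be a finite set of pairwise separated rays. An *$\mathcal I$-link* between $R,R'\in\mathcal I$ is a path from $R$ to $R'$ that is apart from all other members of $\mathcal I$. The *ray graph* $\Gamma(\mathcal I)$ has vertex set $\mathcal I$, and two rays are adjacent if an $\mathcal I$-link between them can be chosen far out.

The ray graph is an invariant function of each of its rays.

**Lemma 3.2.** *Let $\mathcal J\subset\mathcal I$. Two rays of $\mathcal J$ are adjacent in $\Gamma(\mathcal J)$ if and only if they are joined in $\Gamma(\mathcal I)$ by a path with no inner vertex in $\mathcal J$. In particular, $\Gamma(\mathcal I)$ is connected if its rays belong to one end.*

*Proof.* By induction we may assume that $\mathcal J=\mathcal I\setminus\{Q\}$. An $\mathcal I$-link between rays of $\mathcal J$ is a $\mathcal J$-link. Far out $\mathcal I$-links from $R$ to $Q$ and from $Q$ to $R'$, together with a segment of $Q$, also form a far out $\mathcal J$-link. This proves sufficiency.

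Conversely, let $R,R'$ be adjacent in $\Gamma(\mathcal J)$ but not in $\Gamma(\mathcal I)$. Follow a far out $\mathcal J$-link from $R$ until it first enters $N(Q)\cup N(R')$, and then take a shortest path to the ray so approached. The last piece lies in the neighborhood of that ray, so by separation it is apart from the other rays. We obtain an $\mathcal I$-link from $R$ to $Q$ or to $R'$, and far enough out it cannot end on $R'$. Thus $R$ is adjacent to $Q$, and by symmetry so is $R'$.

For the last assertion take $\mathcal J=\{R,R'\}$. ∎

Now fix an infinite family $\mathcal R$ of pairwise separated rays in one end.

**Definition 3.3.** A *position* consists of:

- finite connected sets $B_1,\dots,B_m$;
- tails $T_1,\dots,T_m$ of distinct rays of $\mathcal R$, with $T_i$ starting in $B_i$;
- paths $P_{ij}$ from $B_i$ to $B_j$, for some pairs $i,j$.

We require the sets $B_i\cup T_i$ and $P_{ij}$ to form an $r$-fat model. We say that *pebble $i$ occupies* the ray of $T_i$. A second position *extends* the first if it keeps the paths $P_{ij}$ and its sets $B_i$ contain the old ones.

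There are three basic extensions. In the last two, $\mathcal I\subset\mathcal R$ is finite and contains the occupied rays.

- *Add.* Put a new pebble on a far out tail of an unoccupied ray.
- *Slide.* Suppose the ray of pebble $i$ is adjacent in $\Gamma(\mathcal I)$ to an unoccupied ray $R'$. Take a far out $\mathcal I$-link between them. Add to $B_i$ this link and the segment of $T_i$ leading to it. Replace $T_i$ by the tail of $R'$ that starts where the link ends.
- *Join.* Suppose pebbles $i,j$ occupy adjacent rays of $\Gamma(\mathcal I)$ and $P_{ij}$ is missing. Let $P_{ij}$ be a far out $\mathcal I$-link, and enlarge $B_i,B_j$ along $T_i,T_j$ to meet it.

Each operation gives a position. Indeed, the new links and tails are far from the finite sets already chosen, and are apart from the rays of the pebbles not involved.

**Lemma 3.4.** *There are a position and two of its pebbles that are not joined in any extension.*

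*Proof.* Otherwise add pebbles one at a time, and join each to all its predecessors. The increasing unions of the sets $B_i$, with the paths $P_{ij}$, form an $r$-fat model of $K_\infty$. This contradicts (M). ∎

Call a simple path in a graph *bare* if all its vertices have degree 2 in that graph. The empty path is allowed.

**Lemma 3.5.** *There is $M<\infty$ such that, for every finite $\mathcal I\subset\mathcal R$, some bare path of $\Gamma(\mathcal I)$ contains all but at most $M$ vertices.*

*Proof.* Let $Y_m$ be the tree formed by a path $y_{-m},\dots,y_m$ and one more vertex $w$ adjacent to $y_0$. Take the position and the pebbles $i,j$ from Lemma 3.4, and let $m\geq2$ be the number of pebbles. We claim that no ray graph has a vertex of degree at least $m$ or a subgraph $Y_m$.

In a connected graph, unlabeled pebbles can be slid onto any vertex set of the same size. So the pebbles can be brought to any $m$ rays of $\mathcal R$, in some order.

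If a vertex of a ray graph has $m$ neighbors, bring the pebbles to these. Their own ray graph is complete by Lemma 3.2, so $i$ and $j$ can be joined.

If a ray graph contains $Y_m$, bring the pebbles to $y_{-m},\dots,y_{-1}$, say with $i$ nearer to $y_0$ than $j$. Move the pebbles ahead of $j$ one at a time, sending $i$ to $w$ and the others as far as possible towards $y_m$. Then move $j$ to $y_0$ and join it to $i$. Both cases are impossible, which proves the claim.

Now let $v_0,\dots,v_L$ be a longest simple path in $\Gamma(\mathcal I)$. Suppose $2m\le l\le L-2m$ and $v_l$ has a third neighbor $w$. If $w\notin\{v_{l-m},\dots,v_{l+m}\}$, we have found $Y_m$. Otherwise, by symmetry, $w=v_s$ with $l+2\le s\le l+m$. Then the three legs $v_{l-1}\dots v_{l-m}$, $\ v_s\dots v_{s+m-1}$ and $v_{l+1}$ give $Y_m$. So the vertices $v_l$ with $2m\le l\le L-2m$ form a bare path.

A shortest path from an outside vertex to $\{v_0,\dots,v_L\}$ therefore ends at some $v_l$ with $\min(l,L-l)<2m$. By the maximality of $L$, its length is at most $\min(l,L-l)$. Thus every vertex off the bare path is within distance $4m$ of $v_0$ or $v_L$. Since degrees are less than $m$, we may take $M=2m^{4m+1}$. ∎

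## 4. Random walks of graphs with an excluded minor

We first construct a metric from the current. By Theorem 2.2(1),
$$\mathbf P(v\in\gamma)^2\le\Big(\sum_u|\theta(v,u)|\Big)^2\le c(v)\sum_u\frac{\theta(v,u)^2}{c(v,u)}.$$
By (B), the function $v\mapsto\mathbf P(v\in\gamma)$ is therefore in $\ell^2(V)$, and so is $v\mapsto\mathbf P(v\in N(\gamma))$. Fix a strictly positive $\rho\in\ell^2(V)$ with

$$\mathbf P(v\in N(\gamma))\le\rho(v)\qquad(v\in V).\tag{4.1}$$

Give the edge $uv$ the length $\rho(u)+\rho(v)$, and let $d_\rho$ be the resulting metric. The functions $d_\rho(x,\cdot)$ are Dirichlet-finite by (2.1). For a ray $R$ put
$$L(R)=\big(\lim_n d_\rho(x,R_n)\big)_{x\in V}$$
when these limits exist. By Lemma 2.3, $L(X)$ and $L(\gamma)$ have the same law.

**Proposition 4.1.** *This law has no atoms. Consequently, two independent rays, each of them a walk or a flow line, are almost surely separated.*

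*Proof.* Suppose there is an atom of mass $a>0$. Let $\gamma^1,\gamma^2,\dots$ be independent flow lines conditioned on it. By (4.1),
$$\mathbf E\,|N(\gamma^i)\cap N(\gamma^j)|\le a^{-2}\sum_v\rho(v)^2<\infty\qquad(i\ne j),$$
so these rays are pairwise separated. Each has expected length at most $2a^{-1}\sum_v\rho(v)^2$, hence finite length.

Take $x=\gamma^1_l$ in the equality $L(\gamma^1)=L(\gamma^2)$. We find that $\lim_n d_\rho(\gamma^1_l,\gamma^2_n)$ is at most the length of $\gamma^1$ after time $l$, which tends to zero as $l\to\infty$. So for every $s$ we can choose a path $P_s$ from $\gamma^1$ to $\gamma^2$, depending measurably on these two rays only, with
$$\sum_{v\in P_s}\rho(v)<2^{-s}.$$
Since $\rho>0$, these paths eventually avoid every finite set.

For $j\ge3$, independence and (4.1) show that $P_s$ meets $N(\gamma^j)$ with probability at most $2^{-s}/a$. By the Borel–Cantelli lemma, $P_s$ is apart from $\gamma^j$ for all large $s$. The same argument applies to every pair of indices, so almost surely all the graphs $\Gamma(\gamma^1,\dots,\gamma^n)$ are complete. In particular the rays lie in one end, and Lemma 3.5 is contradicted.

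Finally, rays that are not separated come within graph distance $2r$ of each other outside every finite set. As $\rho$ tends to zero at infinity, they have the same value of $L$. For independent rays this has probability zero. ∎

*Proof of Theorem 1.1.* Bounded Lipschitz functions of finitely many coordinates of $L(X)$ are dense in $L^2$ of its law. That space is infinite-dimensional by Proposition 4.1. By Theorem 2.2(2), each such function is the limit along $X$ of a bounded, Dirichlet-finite, harmonic function. ∎

Next fix an end $\omega$ with $p=\mathbf P(X\in\omega)>0$. The indicator of the component of $G\setminus F_n$ that contains $\omega$ is Dirichlet-finite. Including these indicators in Lemma 2.3, we see that $\mathbf P(\gamma\in\omega)=p$, and that the equality of laws persists when $X$ and $\gamma$ are conditioned to lie in $\omega$. Let $\mu_X$ and $\mu_\gamma$ be the conditioned laws, and put $\mu=\frac12(\mu_X+\mu_\gamma)$. Independent samples of $\mu$ are separated by Proposition 4.1.

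**Lemma 4.2.** *There is an invariant function $\alpha$, uniformly distributed on $(0,1)$ under $\mu$, with the following property. Almost surely, if finitely many independent samples are listed so that $\alpha(Q^1)<\dots<\alpha(Q^k)$, then the edges of their ray graph are $Q^1Q^2,\dots,Q^{k-1}Q^k$ and possibly $Q^kQ^1$.*

*Proof.* Let $R^1,R^2,\dots$ be independent samples, and fix $k\ge3$. Consider the event that some bare path of $\Gamma(R^1,\dots,R^n)$ misses at most $M$ vertices, but no bare path contains all of $R^1,\dots,R^k$. By exchangeability it has probability at most $kM/n$. Let $n\to\infty$ and then $M\to\infty$. By Lemma 3.5, almost surely $R^1,\dots,R^k$ lie on a bare path of some larger ray graph. By Lemma 3.2, their own ray graph is then a path or a cycle.

Thus almost surely every finite subfamily has a path or a cycle as its ray graph. By Lemma 3.2, passing to a subfamily of at least three rays preserves this alternative and induces the linear or cyclic order.

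By Fubini's theorem we can fix $R^1,R^2,R^3$ so that these statements hold for almost all $R^4,R^5,\dots$. Write $Q\prec Q'$ if $Q$ precedes $Q'$ in $\Gamma(R^1,R^2,R^3,Q,Q')$. Here a path is directed so that $R^1$ precedes $R^2$. A cycle is traversed from $R^1$ in the direction that meets $R^2$ before $R^3$. The relation $\prec$ is invariant in each argument. Almost surely it is a linear order on $R^4,R^5,\dots$, and it describes their ray graphs in the required way.

Put $\alpha(Q)=\mu\{Q':Q'\prec Q\}$. By the law of large numbers, $\alpha(R^i)$ is the limiting proportion of indices $j$ with $R^j\prec R^i$. So $R^i\prec R^j$ implies $\alpha(R^i)\le\alpha(R^j)$. The rank of $R^4$ among $R^4,\dots,R^n$ is uniform by exchangeability, so $\alpha$ is uniform on $(0,1)$. In particular there are no ties, and $\alpha$ induces the order $\prec$. ∎

We call $\alpha$ the *angle*. Two rays cut out a sector of $G$ that corresponds to the angles between theirs.

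**Lemma 4.3.** *For almost every pair $R,R'$ with $\alpha(R)<\alpha(R')$, there are decreasing components $U_n$ of $G\setminus(F_n\cup N(R)\cup N(R'))$ and an integer $n_0$ with the following property. For $\mu$-almost every $Q$ and all $n\ge n_0$:*

- *if $\alpha(R)<\alpha(Q)<\alpha(R')$, then $U_n$ contains a tail of $Q$;*
- *otherwise $U_n\cap N(Q)$ is finite.*

*The sets $U_n$ and the integer $n_0$ depend measurably on $(R,R')$.*

*Proof.* A ray $Q$ separated from $R$ and $R'$ has a tail in one component $U_n(Q)$ of the graph in question. This component contains all but finitely many vertices of $N(Q)$. Two rays $Q,Q'$ are adjacent in $\Gamma(R,R',Q,Q')$ exactly when $U_n(Q)=U_n(Q')$ for all $n$.

The angles of $R,R'$ divide $(0,1)$ into three intervals. By Lemma 4.2, rays $Q,Q'$ with angles in the same interval are adjacent. Hence $U_n(Q)$ is almost surely constant on each interval, with values $U_n^-,U_n,U_n^+$. If exactly one of the two angles lies in the middle interval, the rays are not adjacent. So $U_n$ differs from both $U_n^\pm$ for all large $n$. Let $n_0$ be the first such $n$. Measurability follows from Fubini's theorem. ∎

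**Proposition 4.4.** *Every invariant event $A\subset\{X\in\omega\}$ agrees almost surely with $\{X\in\omega,\ \alpha(X)\in S\}$ for some Borel set $S$.*

*Proof.* Put $A_1=A$ and $A_2=\{X\in\omega\}\setminus A$, and let $\lambda_l=\mathbf P(A_l,\ \alpha(X)\in\cdot)$. These measures have no atoms, and we must show that they are mutually singular. Suppose instead that $\lambda_1\wedge\lambda_2\ne0$.

Take an infinite independent sample $\mathcal R$ from $\mu$, with first two members $R,R'$. With positive probability $\alpha(R)<\alpha(R')$ and $\lambda_1\wedge\lambda_2$ charges the interval $J=(\alpha(R),\alpha(R'))$. Condition on such a pair, and let $U_n$ be its sectors.

*Crossings occur far out.* Fix $n\ge n_0$. On the event $A_l\cap\{\alpha(X)\in J\}$, the walk has a tail in one of the countably many components of $S(A_l)\cap U_n$. This writes $\lambda_l|_J$ as a countable sum of measures. Some summand for $l=1$ and some summand for $l=2$ are not mutually singular. Let $C_1,C_2$ be the corresponding components; they are apart by Lemma 2.4.

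The minimum of the two summands is nonzero and has no atoms, so it charges four disjoint subintervals of $J$. Therefore, almost surely, for every $n\ge n_0$ the family $\mathcal R$ contains rays with
$$\alpha(R)<\alpha(Q^1)<\alpha(Q^2)<\alpha(Q^3)<\alpha(Q^4)<\alpha(R')$$
such that $Q^1,Q^3$ have tails in $C_1$ and $Q^2,Q^4$ have tails in $C_2$. Let $D_l\subset C_l$ consist of the two tails and a finite path joining their first vertices.

*Crossings let pebbles change places.* Take any position, and order the pebbles by the angles of their rays. By Lemma 4.2 they can be slid to any rays of $\mathcal R$ in the same order. Let $i,j$ be consecutive pebbles. The angles of $\mathcal R$ are dense, so we can put $i$ on $R$, $j$ on $R'$, and the others on rays with angles outside $\overline J$. By Lemma 4.3, we can choose $n$ so large that $U_n$ is apart from all sets of this position. Take $Q^1,\dots,Q^4$ and $D_1,D_2$ for this $n$.

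Let $\mathcal I$ consist of the occupied rays and $Q^1,\dots,Q^4$. In $\Gamma(\mathcal I)$ the ray $R$ is adjacent to $Q^1$, and $R'$ is adjacent to $Q^4$. A far out $\mathcal I$-link from $R$ to $Q^1$ joins $T_i$ to $D_1$. It is apart from $D_2$, from the existing paths, and from the sets and tails of the other pebbles. Choose in the same way a link from $T_j$ to $D_2$, apart also from the first link.

Extend $B_i$ along $T_i$, the first link and $D_1$ to the start of the tail of $Q^3$, and make this tail the new $T_i$. Extend $B_j$ along $T_j$, the second link and $D_2$ to the tail of $Q^2$. Since $D_1,D_2$ are apart from each other and from the old position, we obtain a position. In it, $i$ and $j$ have changed places in the order.

Repeating this, we can make any two pebbles consecutive and then join them. This contradicts Lemma 3.4. ∎

**Proposition 4.5.** *There are a homeomorphism $\psi:\mathbf R/\mathbf Z\to\partial\mathbf D$ and a Dirichlet-finite map $F:V\to\overline{\mathbf D}$ such that $F(Q_\infty)=\psi(\alpha(Q))$ for $\mu$-almost every $Q$.*

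*Proof.* Let $\nu_\gamma$ and $\nu_X$ be the laws of $\alpha$ under $\mu_\gamma$ and $\mu_X$. Their average is Lebesgue measure. Let $I,I'\subset(0,1)$ be disjoint intervals of positive $\nu_\gamma$-measure, with $I$ on the left. Let $\gamma,\gamma'$ be independent with law $\mu_\gamma$.

On the event $\{\alpha(\gamma)\in I,\ \alpha(\gamma')\in I'\}$, let $U=U_{n_0}$ be the sector of this pair and put $W=1/|F_{n_0}|$. Off this event put $W=0$. Define
$$f(v)=\mathbf E\big[W\,\mathbf 1_U(v)\big]/\mathbf EW.$$

An edge leaving $U$ ends in $F_{n_0}\cup N(\gamma)\cup N(\gamma')$. By (4.1), the inequality in (2.1) therefore holds with
$$\sigma(v)=\Big(\mathbf E\big[W\mathbf 1_{F_{n_0}}(v)\big]+2\rho(v)/p\Big)\Big/\mathbf EW.$$
The first term in the parentheses has sum at most 1 over $V$. So $\sigma\in\ell^2(V)$, and $f$ is Dirichlet-finite.

By Lemma 4.3 and dominated convergence, $f(Q_\infty)=\varphi_{I,I'}(\alpha(Q))$ for $\mu$-almost every $Q$, where
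$$\varphi_{I,I'}(s)=\mathbf E\big[W;\ \alpha(\gamma)<s<\alpha(\gamma')\big]/\mathbf EW.$$
This function is continuous. It equals 0 to the left of $I$ and to the right of $I'$, and equals 1 between them. On $I$ it is the distribution function of a measure equivalent to $\nu_\gamma|_I$. On $I'$ it is 1 minus the distribution function of a measure equivalent to $\nu_\gamma|_{I'}$.

We claim that $\nu_\gamma$ has full support. Take $I=(0,s)$ and $I'=(s,1)$, where $s$ is a median of $\nu_\gamma$. All level sets of $\varphi_{I,I'}$ are then $\nu_\gamma$-null, so the limit of $f$ has no atoms under $\mu_\gamma$. If an open interval were $\nu_\gamma$-null, it would have positive $\nu_X$-measure, and $\varphi_{I,I'}$ would be constant on it. The limit of $f$ would then have an atom under $\mu_X$. This contradicts the equality of the two laws.

Hence $\varphi_{I,I'}$ is strictly monotone on each of $I$ and $I'$, for any two such intervals. Let $I_1,\dots,I_4$ be the quarters of $(0,1)$. Then $(\varphi_{I_1,I_3},\varphi_{I_2,I_4})$ maps $\mathbf R/\mathbf Z$ homeomorphically onto the boundary of the unit square. Compose it, and the corresponding pair of functions $f$, with a bi-Lipschitz map of the square onto $\overline{\mathbf D}$. This gives $\psi$ and $F$. ∎

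*Proof of Theorem 1.2.* We argue for any end $\omega$ of positive probability, on the event $\{X\in\omega\}$. If $G$ has one end, this event is certain.

Let $\Phi(v)=\mathbf E_vF(X_\infty)$. By Theorem 2.2(2), $\Phi$ is harmonic and Dirichlet-finite, and $\Xi=\Phi(X_\infty)$ equals $\psi(\alpha(X))$ on our event. The limit of $F$ has the same law under $\mu_X$ and $\mu_\gamma$, hence also under $\mu$. So the conditional law of $\Xi$ is the image of Lebesgue measure under $\psi$. This proves (1). It also gives $|\Phi|<1$, because $F(X_\infty)$ is not almost surely constant.

Part (2) follows from Proposition 4.4 and Theorem 2.2(3), and part (3) from Lemma 4.2. ∎

*Proof of Theorem 1.3.* Choose $r$ so that $K_{k+1,n}$ is not an $r$-fat minor; then (M) holds. Ends of positive probability have just been treated. Let $e$ be the end of $X$, and let $\Omega_0$ be the event that $e$ is an end of probability zero. Let $Z$ be a real invariant function that generates the invariant events modulo null sets. The assertion is that, almost surely on $\Omega_0$, the conditional law of $Z$ given $e$ is supported on at most $k$ points.

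Suppose not. Then there are disjoint rational intervals $J_0,\dots,J_k$ such that the events $A_i=\{Z\in J_i\}$ all have positive conditional probability given $e$, on a subset of $\Omega_0$ of positive measure. By countability, the same holds for the events that $X$ has a tail in $C_i$, for suitable components $C_i$ of $S(A_i)$. The law of $e$ has no atoms on $\Omega_0$. So there are distinct ends $\omega_1,\dots,\omega_n$ and rays $R_{ij}\subset C_i$ belonging to $\omega_j$. We may assume that $R_{ij}$ starts at a vertex $x_i$ that does not depend on $j$.

Choose $a$ so that $F_a$ contains all $x_i$ and the ends $\omega_j$ lie in distinct components $D_j$ of $G\setminus F_a$. The sets $D_j'=D_j\setminus F_{a+r}$ are pairwise apart. Cut $R_{ij}$ at the vertex following its last visit to $F_{a+r}$, and let $B_i$ be the union over $j$ of the initial parts.

Choose $b\ge a+r$ with $N(B_i)\subset F_b$ for all $i$. Let $B_j'$ be the component of $G\setminus F_b$ that contains $\omega_j$. Let $P_{ij}$ be the segment of $R_{ij}$ from the cut to its next visit to $B_j'$. Then
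$$B_i\subset C_i,\qquad B_j'\subset D_j',\qquad P_{ij}\subset C_i\cap D_j',$$
and $B_i$ is apart from $B_j'$. The sets $C_i$ are pairwise apart by Lemma 2.4. We have built an $r$-fat model of $K_{k+1,n}$, a contradiction. ∎

**Remark 4.6.**

1. Among minor-closed classes of countable graphs, Theorem 1.1 cannot be extended. A class containing $K_\infty$ contains $\mathbf Z^3$, which is transient and has only constant bounded harmonic functions.
2. Two points over an end do occur for planar graphs. Take the product of a 3-regular tree with an edge, which is planar. Replace each rung at distance $j$ from the root by a path of length $2^j$. The expected number of crossings of these rungs is $O(2^{-j})$, so the walk changes copies of the tree only finitely often. By symmetry, both final copies are possible over almost every end.

## 5. Random walks of transitive graphs

Since the circle is determined by $G$, the automorphisms of $G$ act on it. To identify this action we use the following results.

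**Theorem 5.1.**

1. ([W, §5]) *An infinite recurrent vertex-transitive graph is roughly isometric to $\mathbf Z$ or $\mathbf Z^2$.*
2. ([Tu], [Ga], [CJ]) *Let $\Lambda$ be a group of homeomorphisms of the circle. Suppose that every sequence of distinct elements has a subsequence that converges to a constant, locally uniformly off one point. Then the orientation-preserving subgroup of $\Lambda$ is conjugate to a Fuchsian group.*

*Proof of Theorem 1.4.* By Theorem 5.1(1) we may assume that $G$ is transient. Take $\Phi$ from Theorem 1.2. Write $\Xi(R)=\Phi(R_\infty)$, and let $\nu$ be the law of $\Xi(X)$.

*The action.* Let $\beta\in\operatorname{Aut}G$, and let $X^1,X^2,\dots$ be independent walks from $o$. Then $\beta X^1,\beta X^2,\dots$ are independent walks from $\beta o$, with the same ray graphs. By Theorem 2.2(3), the conclusions of Theorem 1.2 hold for every starting point. Hence $\Xi(X^j)\mapsto\Xi(\beta X^j)$ is a bijection between dense subsets of the circle that preserves or reverses the cyclic order. It extends to a homeomorphism $\tau_\beta$.

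The graph of $\tau_\beta$ is almost surely the support of the law of $(\Xi(X),\Xi(\beta X))$. So $\tau_\beta$ is not random, and $\Xi(\beta X)=\tau_\beta(\Xi(X))$ almost surely. It follows that $\tau$ is a homomorphism. Let $\Lambda$ be its image and $K$ its kernel.

We will use the following consequence of (2.2) and the Cauchy–Schwarz inequality. If the functions $f_n$ have bounded energy, and $f_n(u)-f_n(v)\to0$ on each edge, then

$$\mathbf E\,|f_n(X_\infty)-f_n(o)|\to0.\tag{5.1}$$

*Convergence.* Suppose $d(o,\beta_no)\to\infty$. The maps $\Phi\circ\beta_n$ have equal energy. Their increments on each edge tend to zero, because the increments of $\Phi$ are square summable. Pass to a subsequence with $\Phi(\beta_no)\to a$. By (5.1), $\tau_{\beta_n}\to a$ in $L^1(\nu)$. In particular $|a|=1$.

Along a further subsequence, $\tau_{\beta_n}\to a$ on a set $D$ of full measure, and $\tau_{\beta_n}^{-1}(-a)$ tends to a point $b$. The set $D$ is dense. So any compact subset of $\partial\mathbf D\setminus\{b\}$ lies in a closed arc that misses $b$ and has endpoints in $D$. For large $n$ the image of this arc misses $-a$, and its endpoints tend to $a$. Thus $\tau_{\beta_n}\to a$ locally uniformly off $b$.

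In particular, the orbit $Ko$ is finite. Since $K$ is normal, all its orbits have the same diameter.

*Stabilizers.* The stabilizer $A_o$ of $o$ preserves $\nu$. The homeomorphisms that preserve $\nu$ form a compact group conjugate to $O(2)$, on which convergence in $L^1(\nu)$ is the same as uniform convergence. If $\beta_n$ fixes $F_n$ pointwise, then (5.1) applied to $\Phi\circ\beta_n-\Phi$ shows that $\tau_{\beta_n}$ tends to the identity. Some neighborhood of the identity in $O(2)$ contains no nontrivial subgroup. So the pointwise stabilizer of some $F_n$ lies in $K$. It has finite index in $A_o$, and therefore $\tau(A_o)$ is finite.

*Conclusion.* For every $n$, the set $\{\tau_\beta:\beta o\in F_n\}$ is now finite. So the convergence proved above applies to every sequence of distinct elements of $\Lambda$. By Theorem 5.1(2), $\Lambda$ has a Fuchsian subgroup of index at most two.

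The group $\Lambda$ acts transitively, with finite stabilizers, on the quotient graph $K\backslash G$, which is roughly isometric to $G$. Hence $\Lambda$ is finitely generated, roughly isometric to $G$, and one-ended. A finitely generated Fuchsian group that is not cocompact is virtually free, and so is not one-ended. Our Fuchsian group is therefore cocompact, and $G$ is roughly isometric to the hyperbolic plane. ∎

A finitely generated group is *accessible* if it splits as a finite graph of groups with finite edge groups and with finitely generated vertex groups that have at most one end. Finitely presented groups are accessible, and so are all torsion-free finitely generated groups.

**Corollary 5.2.** *Suppose that a Cayley graph of an accessible group coarsely excludes $K_\infty$. Then the group is virtually a free product of free groups and closed surface groups. If it has one end, it is virtually a closed surface group.*

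*Proof.* A finitely generated subgroup is coarsely embedded, so Theorem 1.4 applies to every one-ended vertex group. A group roughly isometric to the Euclidean or hyperbolic plane is virtually a closed surface group; this is the classical rigidity that follows from Gromov's polynomial growth theorem and Theorem 5.1(2). This also proves the last assertion.

A finite graph of finite groups and virtual surface groups, with finite edge groups, is residually finite and has finitely many conjugacy classes of finite subgroups. It therefore has a torsion-free subgroup of finite index. That subgroup acts on the Bass–Serre tree with trivial edge stabilizers, so it is a free product of the stated form. ∎
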